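# Bogoliubov theory and the $N^{5/3}$ law for bosonic matter

Claude

*Autonomous unpublished manuscript*

**Abstract.** The ground state energy $E(N)$ of $N$ charged bosons and $N$ optimally placed static nuclei is of order $-N^{5/3}$, by results of Dyson–Lenard (1967) and Lieb (1979). We determine the sharp constant and the next term:
$$E(N)=-A_1N^{5/3}-A_2N^{3/2}+o(N^{3/2}).$$
The first term comes from the jellium energy of the nuclei in the condensate. The second comes from the Bogoliubov variational principle.

**Contents**

1. Coulomb systems in a ball: 1.1 Coulomb energy; 1.2 Jellium; 1.3 Quadratic Hamiltonians; 1.4 Bosons in a ball
2. Bosonic matter: 2.1 Introduction; 2.2 Hartree minimizers; 2.3 Energy of the nuclei; 2.4 Correlation energy; 2.5 Ground state energy

Appendix

## 1 Coulomb systems in a ball

This section contains the general estimates. The main theorem is stated in Section 2.1. The letters $C,c$ denote positive constants that do not depend on particle numbers or positions.

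### 1.1 Coulomb energy

A *configuration* $\nu$ is a finite sum of unit masses at distinct points of $\mathbb R^3$. We consider charges $f=\nu-\rho$ with $0\le\rho\in L^1\cap L^2$, and write $|f|=\nu+\rho$, $n=\nu(\mathbb R^3)$ and $\bar n=\int\rho$. Define
$$W_{F,G}(f)=\frac12\iint_{x\ne x'}\frac{F(x)G(x')}{|x-x'|}\,df(x)\,df(x'),\qquad W_F=W_{F,F},\qquad W=W_1 .$$
For $a>0$ let $Y_a(x)=(1-|x|/a)_+^3/|x|$ and $w_a=|x|^{-1}-Y_a$. Then $w_a(0)=3/a$ and
$$\widehat w_a(k)=24\pi\,\frac{a|k|-\sin a|k|}{a^3|k|^5}\asymp\frac1{k^2(1+a^2k^2)} .$$
With $[f]_a^2=\iint w_a(x-x')\,df\,df\ge0$, we have
$$W(f)=\frac12\iint_{x\ne x'}Y_a(x-x')\,df\,df+\frac12[f]_a^2-\frac{3n}{2a}.\tag{1.1}$$

We localize into balls by a variant of the sliding methods of [CLY88, GS95], using a decomposition as in [HS02]. On balls $B=B(y,r)$ with $0<r<R$, consider the measure
$$d\pi(B)=2R^{-2}r\,dr\,\frac{dy}{|B|}.$$
Two balls of radius $r$ at distance $t\le 2r$ overlap in the fraction $1-\frac{3t}{4r}+\frac{t^3}{16r^3}$ of their volume. Integration gives $\int1_B(x)1_B(x')\,d\pi=(1-|x-x'|/2R)_+^3$, and hence
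$$W(f)=\int W(1_Bf)\,d\pi(B)+\frac12[f]_{2R}^2-\frac{3n}{4R}.\tag{1.2}$$
Note also that $\int1_B(x)\,d\pi=1$ and $\int r^{-1}1_B(x)\,d\pi=2/R$.

Let $\|F\|_B$ be the $H^2$-norm of $F$ on $B$, after $B$ has been rescaled to the unit ball. This norm controls the supremum and is submultiplicative up to a constant. Put
$$S_a(f)=[f]_a^2+\iint_{x\ne x'}Y_a(x-x')\,d|f|\,d|f| .$$
The next lemma is proved in the Appendix.

**Lemma 1.1** (Coulomb estimates).

(i) *For all $a>0$, $S_a(f)\le4W(f)+C(n/a+a^2\|\rho\|_2^2)$. In particular, $W(f)\ge-Cn^{2/3}\|\rho\|_2^{2/3}$.*

(ii) *If $f$ is supported in a ball $B$ of radius $r\ge a$, then*
$$(n-\bar n)^2\le CrS_a(f),\qquad |W_{F,G}(f)|\le C\|F\|_B\|G\|_B\,\big(S_a(f)+n/a\big).$$

(iii) *If $f$ is supported in $B$ and a number $\widetilde W$ satisfies $\widetilde W\ge W(f)-\frac18(S_a(f)+n/a)$ for all $a\le r$, then*
$$\widetilde W\ge\frac cr(n-\bar n)^2-C\Big(\bar n^{2/3}\|\rho\|_2^{2/3}+r^{1/2}\|\rho\|_2+\frac nr\Big).$$

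We shall flatten slowly varying densities by inversions. Given $y,b\in\mathbb R^3$ with $b\neq0$, let $\mathcal I$ be the inversion in the sphere through $y$ with center $p=y+3b/|b|^2$, and let $\Omega(x)=|y-p|^2/|x-p|^2$. For $b=0$ take $\mathcal I=\mathrm{id}$ and $\Omega=1$. The map $\mathcal I$ has Jacobian $\Omega^3$, sends closed balls avoiding $p$ to balls, and satisfies
$$|\mathcal Ix-\mathcal Ix'|=\Omega(x)^{1/2}\Omega(x')^{1/2}|x-x'|.\tag{1.3}$$
If $B=B(y,r)$ and $r|b|\le1$, Taylor's formula gives
$$\big\|\Omega^{-1/2}-1+\tfrac13b\cdot(x-y)\big\|_B+\big\|\Omega^3e^{-2b\cdot(x-y)}-1\big\|_B\le Cr^2|b|^2 .\tag{1.4}$$

### 1.2 Jellium

Let $B_n$ be the closed centered ball of volume $n$, and let $J(n)$ be the minimum of $W(\nu-1_{B_n})$ over configurations of $n$ points in $B_n$. The *jellium energy*
$$e_{\rm J}=\lim_{n\to\infty}J(n)/n$$
exists [LN75], and $-1.451<e_{\rm J}<-1.444$ (see [LN75, LLS19]).

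Call a random charge $\nu-\rho$ *balanced* if $\mathbb E\nu=\rho$. Independent balanced charges do not interact on average, so $\mathbb EW$ is additive on them. A Poisson process of intensity $\rho$ gives a balanced charge with $\mathbb EW=0$.

We also use an elementary covering fact. Let $U$ be a 2-bi-Lipschitz image of a cube of side $s_0$, or a dyadic cube of side $s_0$ with a concentric ball of comparable size removed. The maximal dyadic cubes in $U$ of side $s\ge1$ satisfy
$$\sum s^2\le Cs_0^2\log(2+s_0),\qquad\text{uncovered volume}\le Cs_0^2.\tag{1.5}$$
Indeed, those of side $s$ lie within distance $Cs$ of $\partial U$.

**Lemma 1.2** (Surface corrections).

(i) *For every cube $Q$ of side $s\ge1$ there is a balanced charge $g=\nu-1_Q$ in $Q$, whose law is invariant under reflection through the center of $Q$, such that $\mathbb EW(g)\le e_{\rm J}s^3+Cs^2$.*

(ii) *For every ball $B$, every $\rho_0>0$ and every configuration $\nu$ of $n$ points in $B$,*
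$$W(\nu-\rho_01_B)\ge\rho_0^{1/3}\big(e_{\rm J}n-Cn^{2/3}\log(2+n)\big).$$

By Lemma 1.1, the charge in (i) also satisfies
$$\mathbb ES_{1/2}(g)\le Cs^3,\qquad \operatorname{Var}\nu(Q)\le Cs^4.\tag{1.6}$$

*Proof.* 1. Split $Q$ into six congruent tetrahedra. Let $\Delta$ be one of them, with a vertex at $0$. As in [GS95], the set $\Delta\cap(\Delta+x)$ is empty or homothetic to $\Delta$. Its volume is $|\Delta|(1-|x|/a)_+^3$, where $a\ge cs$ depends only on the direction of $x$.

Let $f_m$ be a minimizer for $J(m)$, and let $B'$ be the centered ball whose radius exceeds that of $B_m$ by $2s$. Move $\Delta$ by a uniform rotation and a uniform translation in $B'$. Restrict $f_m$ to the image and move it back. The resulting random charge $g$ has mean zero because $f_m$ is neutral. By (1.1),
$$\mathbb EW(g)\le\frac{|\Delta|}{|B'|}\Big(J(m)+\frac{Cm}s\Big)\le e_{\rm J}|\Delta|+Cs^2$$
for large $m$.

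If the background of $g$ misses part of $\Delta$, add that part together with a Poisson process of the same intensity. This does not change $\mathbb EW$. Take such charges independently in the six tetrahedra, and reflect the result with probability $1/2$. This proves (i).

2. For (ii), scale to $\rho_0=1$ and center $B$ at $0$. We first show that
$$W(\nu-1_B)\ge J(n).\tag{1.7}$$
Let $U=(1_B-1_{B_n})*|x|^{-1}$. By Newton's theorem, $U=U(0)$ on the smaller of the two balls. Moreover, $U\le U(0)$ everywhere if $B_n\subset B$, and $U\ge U(0)$ everywhere otherwise. In both cases $\int U\,d(\nu-1_{B_n})\le0$, so $W(\nu-1_B)\ge W(\nu-1_{B_n})$.

A point outside $B_n$ feels a potential that is superharmonic there, vanishes at infinity and has negative mean on $\partial B_n$. It can therefore be moved to $\partial B_n$ without raising the energy. This proves (1.7).

3. Let $n\ge1$. Place $B_n$ at the center of a dyadic cube $Q'$ of comparable size, and put a uniformly rotated minimizer for $J(n)$ in it. Fill $Q'\setminus B_n$ with the charges from (i) on the cubes in (1.5), and with a Poisson process on the rest. Pack a large ball $B_m$ with independent copies of this arrangement, using a Poisson process near $\partial B_m$.

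The rotated charges are neutral and radial on average, so they have no mean interaction with each other. The total charge $g$ therefore satisfies
$$\mathbb EW(g)\le\frac{m+o(m)}{|Q'|}\Big(J(n)+e_{\rm J}(|Q'|-n)+Cn^{2/3}\log(2+n)\Big).$$
Its mean number of points is $m$. Hence (1.7) gives $\mathbb EW(g)\ge(e_{\rm J}-\epsilon)m-C_\epsilon$ for every $\epsilon>0$. Letting $m\to\infty$ and then $\epsilon\to0$, we obtain $J(n)\ge e_{\rm J}n-Cn^{2/3}\log(2+n)$. ∎

### 1.3 Quadratic Hamiltonians

For $t,w>0$ put
$$\Theta(t,w)=\tfrac12\big(t+w-\sqrt{t^2+2tw}\big)=-\min_{\lambda\ge0}\big[\lambda t+w\big(\lambda-\sqrt{\lambda(1+\lambda)}\big)\big].\tag{1.8}$$
This function decreases in $t$, increases in $w$ and is at most $w/2$. Foldy's constant $I_0$ [Fo61] is defined by
$$\int_{\mathbb R^3}\Theta\Big(k^2,\frac{4\pi\varrho}{k^2}\Big)\frac{dk}{(2\pi)^3}=I_0\varrho^{5/4},\qquad I_0=\frac{(4\pi)^{5/4}}{4\pi^2}\int_0^\infty\big(1+t^4-t^2\sqrt{t^4+2}\big)dt.\tag{1.9}$$

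**Lemma 1.3** (Comparison of quadratic Hamiltonians). *Let $h>0$ have an eigenbasis with eigenvalues $h_j$. Let $w$ be Hilbert–Schmidt and real in this basis, with $0\le w\le\sigma h^{-1}$. Then, on Fock vectors with finite particle number expectation,*
$$d\Gamma(h+w)+\frac12\sum_{i,j}w_{ij}(a_i^*a_j^*+a_ia_j)\ge-\sum_j\Theta(h_j,\sigma/h_j).$$

*Proof.* Compressing $w$ to finitely many modes preserves the hypotheses, and the compressions converge in Hilbert–Schmidt norm. So we may work in finite dimensions.

There the minimum is attained by a quasi-free pure state [Na11, Theorem 1.7]. With $Y=2h^{1/2}wh^{1/2}\le2\sigma$, it is given by the harmonic oscillator formula
$$\tfrac12\operatorname{Tr}\big[(h^2+Y)^{1/2}-h-\tfrac12h^{-1}Y\big].$$
Along $Y_s=Y+s(2\sigma-Y)$, the derivative of this expression is
$$\tfrac14\operatorname{Tr}\big[\big((h^2+Y_s)^{-1/2}-h^{-1}\big)(2\sigma-Y)\big]\le0,$$
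by operator monotonicity. The value at $s=1$ is the claimed bound. ∎

### 1.4 Bosons in a ball

Let $B$ be the unit ball and $m$ a probability density on $B$. On $L^2(B,m)$ let $T$ be the Neumann operator with form $\int_B|\nabla F|^2m$. We write $\mu=\sum_{i=1}^n\delta_{x_i}$.

**Lemma 1.4** (Bogoliubov bound in a ball). *For every $\epsilon>0$ there are $\eta>0$ and $C_\epsilon$ with the following property. Suppose that $\big||B|m-1\big|\le\eta$, $\kappa>0$, $\bar n\ge0$, and that*
$$\kappa n^{4/3}\le\eta M,\qquad\kappa^2nM\le\eta^2\qquad\text{for some }M\ge1.$$
*Then, on the $n$-boson space over $L^2(B,m)$,*
$$\sum_iT_i+\kappa W(\mu-\bar nm)\ge-(1+\epsilon)I_0|B|^{-1/4}(\kappa n)^{5/4}-C_\epsilon\kappa n .$$

*Proof.* 1. Let $v=m*|x|^{-1}$ and $v_0=\int vm$. Both are of order one on $B$. Define the kernel
$$w(x,x')=|x-x'|^{-1}-v(x)v(x')/v_0 .$$
Then
$$W(\mu-\bar nm)=\sum_{i<j}w(x_i,x_j)+\frac1{2v_0}\Big[\Big(\sum_iv(x_i)-\bar nv_0\Big)^2-\sum_iv(x_i)^2\Big].$$
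Thus $W(\mu-\bar nm)\ge\sum_{i<j}w_{ij}-Cn$, where $w_{ij}=w(x_i,x_j)$. Using the same identity with $\bar n=\sum v(x_i)/v_0\le Cn$, together with Lemma 1.1(i), we also get
$$\sum_{i<j}w_{ij}\ge-Cn^{4/3}.\tag{1.10}$$

The integral operator $w$ on $L^2(B,m)$ annihilates constants, and it is nonnegative by the Cauchy–Schwarz inequality. For $F\perp1$,
$$(F,wF)\le\sup_u\Big\{2\operatorname{Re}\int_B\overline Fu\,m-\frac1{4\pi}\int_{\mathbb R^3}|\nabla u|^2\Big\}\le4\pi\|m\|_\infty(F,T^{-1}F).\tag{1.11}$$

2. Let $P$ project onto constants and put $\mathcal N=\sum_iP_i^\perp$, so that $\sum_i T_i\ge c\mathcal N$. Following [LNSS15], identify the $n$-boson space with the subspace $\{\mathcal N\le n\}$ of the Fock space over $\{1\}^\perp$. Since $P_iw_{ij}P_i=0$,
$$\sum_{i<j}w_{ij}=d\Gamma(w)(n-\mathcal N)+\frac12\Big(\sum_{p,q}w_{pq}a_p^*a_q^*\sqrt{(n-\mathcal N)(n-\mathcal N-1)}+{\rm h.c.}\Big)+K_3+K_4 .$$
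Here $w_{pq}$ are matrix elements in a real eigenbasis of $T$, and $K_l$ collects the terms with $l$ projections $P^\perp$.

The kernel satisfies $w\ge-C$ and $\sup_{x'}\int w(x,x')^2m(x)\,dx\le C$. The first bound gives $K_4\ge-C\mathcal N^2$. By the second bound and Cauchy–Schwarz, the block of $K_3$ between $\mathcal N=k$ and $\mathcal N=k+1$ has norm at most $C\sqrt{nk}\,(k+1)$. The block of the pair term between $k$ and $k+2$ has norm at most $Cn(k+1)$.

3. Localize with a smooth quadratic partition of unity in $\mathcal N/M$, subordinate to $\{\mathcal N\le2M\}$ and $\{\mathcal N\ge M\}$. This multiplies the above blocks by factors $1+O(M^{-2})$. The localization error is therefore at most
$$C\kappa nM^{-2}(\mathcal N+1)\le C\eta\mathcal N+C\kappa n.$$
On $\{\mathcal N\ge M\}$, the operator $(1-C\eta)\sum T_i+\kappa\sum w_{ij}$ is nonnegative for small $\eta$, by (1.10).

On $\{\mathcal N\le M'\}$, where $M'=\min(2M,n)$, we drop $K_3$ and $K_4$ and replace both $n-\mathcal N$ and the square root by $n$. For a lower bound this costs at most
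$$C\kappa\sqrt{nM'}\,(\mathcal N+1)\le C\eta\mathcal N+C\kappa n.$$
Lemma 1.3 and (1.11) now give
$$\sum_iT_i+\kappa W(\mu-\bar nm)\ge-\sum_j\Theta(h_j,\sigma/h_j)-C\kappa n,\qquad\sigma=4\pi\kappa n\|m\|_\infty,$$
where the $h_j$ are the positive eigenvalues of $(1-C\eta)T$.

4. By the min-max principle and Weyl's law for the Neumann Laplacian on $B$, for small $\eta$ we have $h_1\ge c$ and
$$\#\{j:h_j\le t\}\le(1+\epsilon/2)\frac{|B|\,t^{3/2}}{6\pi^2}+C_\epsilon .$$
Integrate this against $-\partial_t[\Theta(t,\sigma/t)]\ge0$ over $t\ge h_1$. The claim follows from (1.9) and $\Theta(h_1,\sigma/h_1)\le C\sigma$. ∎

## 2 Bosonic matter

### 2.1 Introduction

Consider $N$ bosons of charge $-1$ and $N$ nuclei of charge $+1$, fixed at distinct points $X=(X_1,\dots,X_N)$. The Hamiltonian is
$$H_{N,X}=\sum_{i=1}^N(-\Delta_i)-\sum_{i,k}\frac1{|x_i-X_k|}+\sum_{i<j}\frac1{|x_i-x_j|}+\sum_{k<l}\frac1{|X_k-X_l|},$$
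acting on $\bigotimes^N_{\rm sym}L^2(\mathbb R^3)$. The ground state energy is
$$E(N)=\inf_X\,\inf\operatorname{spec}H_{N,X}.$$

Dyson and Lenard [DL67] proved that $E(N)\ge-CN^{5/3}$, and Brydges and Federbush [BF76] improved the constant. Lieb [Li79] proved that $E(N)\le-cN^{5/3}$, using a product state with suitably placed nuclei. Together these bounds form the $N^{5/3}$ law, which shows that matter collapses without the Pauli principle; see [LS10, Chapter 7]. The constants in the two bounds do not match, and we know of no earlier proof that $E(N)/N^{5/3}$ converges.

When the positive particles are bosons of finite mass, the exponent is $7/5$ [Dy67, CLY88]. The sharp constant in that case was established by Lieb and Solovej [LS04] and Solovej [So06]. Here we solve the corresponding problem for static nuclei, and we also find the second term.

The leading term is described by
$$\mathcal E(u)=\int_{\mathbb R^3}|\nabla u|^2+e_{\rm J}\int_{\mathbb R^3}|u|^{8/3},\qquad-A_1=\inf_{\|u\|_2=1}\mathcal E(u)<0 .$$
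This problem is mass-subcritical, and we recall its known properties. The nonnegative minimizers are the translates of one positive, radial, exponentially decaying function $\Phi$, and minimizing sequences are compact up to translations [Lio84, Kw89]. Since $\Phi$ is nondegenerate [Kw89], Weinstein's estimate [We86] gives $c,\epsilon_0>0$ such that
$$\mathcal E(u)+A_1\ge c\inf_y\|u-\Phi(\cdot-y)\|_{H^1}^2\quad\text{if }u\ge0,\ \|u\|_2=1,\ \mathcal E(u)\le-A_1+\epsilon_0.\tag{2.1}$$
By Harnack's inequality and interior elliptic estimates, the derivatives of $\log\Phi$ of orders one to three are bounded.

**Theorem 2.1** (Ground state energy of bosonic matter). *As $N\to\infty$,*
$$E(N)=-A_1N^{5/3}-A_2N^{3/2}+o(N^{3/2}),\qquad A_2=I_0\int_{\mathbb R^3}\Phi^{5/2}.$$
*Moreover, for any sequence of positions with $\inf\operatorname{spec}H_{N,X}\le-A_1N^{5/3}$, the measures $N^{-1}\sum_k\delta_{N^{1/3}X_k}$ converge weakly to $\Phi^2$ after suitable translations.*

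**Remark.** (i) By scaling, $A_1$ is $e_{\rm J}^2$ times a constant determined by the positive solution of $-\Delta Q+Q=Q^{5/3}$. The known bounds on $e_{\rm J}$ thus fix $A_1$ to about one percent. The exact value of $e_{\rm J}$ is the Wigner crystallization problem, which we neither solve nor use.

(ii) We treat only the neutral system with unit charges.

Our starting point is the proposal of Nam [Na11], made for bosonic atoms, that the first correction to Hartree theory is found by minimizing over coherent shifts of quasi-free states. For atoms this was proved in [LNSS15]. In bosonic matter the system has size $N^{-1/3}$, while the correlations have the much shorter range $N^{-1/2}$. We therefore apply the principle locally, as Lieb and Solovej [LS01] did for a uniform background.

To see the correction, the energy of the nuclei must be known with relative error $o(N^{-1/6})$. Local density approximations for classical Coulomb systems were proved in [LLS18], and quantitative expansions were obtained by screening and transport in [AS21, Se23]. We use inversions and random thinning instead. The passage from jellium to charges of constant mean density is in the spirit of [LLS19].

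### 2.2 Hartree minimizers

From now on $N$ is large and
$$L=N^{1/3},\qquad R=L^{1/2}\log^2L,\qquad\beta=R/L.$$
Note that $N\log L/R=o(NL^{-1/2})$. After a dilation by $L^2$, the operator $H_{N,X}$ becomes $L^2H_\nu$, where $\nu$ is the configuration of the nuclei, $\mu=\sum_i\delta_{x_i}$, and
$$H_\nu=L^2\sum_i(-\Delta_i)+W(\mu-\nu).$$
We have to prove that
$$\inf_\nu\,\inf\operatorname{spec}H_\nu=-A_1N-A_2NL^{-1/2}+o(NL^{-1/2}).\tag{2.2}$$

Fix $\nu$. Since the system is neutral, the Hartree problem
$$\mathcal H_\nu=\min_{\|\phi\|_2^2=N}\big[L^2\|\nabla\phi\|_2^2+W(\nu-|\phi|^2)\big]$$
has a positive minimizer $\phi\in H^2$ [Li81, Section VII]. Put $\rho=\phi^2$ and $f=\nu-\rho$. The Hartree equation reads $h\phi=0$, where $h=-L^2\Delta+V\ge0$ and $V+f*|x|^{-1}$ is constant. Expanding $\mu-\nu=(\mu-\rho)-f$ gives the exact identity
$$H_\nu=\mathcal H_\nu+\sum_ih_i+W(\mu-\rho).\tag{2.3}$$

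Let $t=L^2\|\nabla\phi\|_2^2/N$. By the Sobolev and Hölder inequalities, $\int\rho^3\le Ct^3N$ and $\|\rho\|_2^2\le Ct^{3/2}N$. By Lemma 1.1(i), both $W(f)$ and $W(\mu-\rho)$ are at least $-Ct^{1/2}N$.

In the lower bound we need only those $\nu$ with $\inf\operatorname{spec}H_\nu\le0$, and we assume this whenever $\phi$ denotes the Hartree minimizer. Then (2.3) gives $t\le C$ and $W(f)\le CN$, so that
$$L^2\|\nabla\phi\|_2^2+[f]_{2R}^2+\int\rho^p\le CN\qquad(1\le p\le3).\tag{2.4}$$

Let $b$ be a vector field with
$$|\partial^\alpha b|\le CL^{-1-|\alpha|}\qquad(|\alpha|\le2).\tag{2.5}$$
For $B=B(y,r)$ with $r<R$, let $2B=B(y,2r)$ and $\bar n_B=\int_B\rho$. Define
$$\delta_B(b)=r\,\frac{\|\nabla\phi-b\phi\|_{L^2(2B)}}{\|\phi\|_{L^2(2B)}},\qquad\delta'_B=\frac{r^{1/2}}{L^2}\inf_{c'\in\mathbb R}\|V-c'\|_{L^2(2B)},\qquad\varepsilon_B=\delta_B(b)+\delta_B'+\beta^2.$$
Call $B$ *good* if
$$\delta_B(0)\le1/\log L,\qquad\delta_B'\le1/\log L,\qquad\bar n_B\le L^{1/3}|B|,$$
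and *bad* otherwise. On good balls, $\varepsilon_B\le C/\log L$.

**Lemma 2.2** (Local structure of Hartree minimizers).

(i) $\displaystyle\int|B|\,\delta_B'^2\,d\pi\le CR^6L^{-4}[f]_{2R}^2$.

(ii) *If $B$ is good, then $\|c_B\,\phi\,e^{-b(y)\cdot(x-y)}-1\|_B\le C\varepsilon_B$ for some $c_B>0$.*

(iii) $\displaystyle\int_{\rm bad}\big(\bar n_B^{2/3}\|\rho\|_{L^2(B)}^{2/3}+r^{1/2}\|\rho\|_{L^2(B)}\big)\,d\pi\le CN/R$.

*Proof.* 1. For each $r<R$, Plancherel's theorem gives
$$\begin{aligned}\int\inf_{c'}\|V-c'\|_{L^2(2B)}^2\frac{dy}{|B|}&\le\frac C{r^3}\int_{|z|\le4r}\|V(\cdot+z)-V\|_2^2\,dz\\&\le C\int\min(k^2R^2,1)\frac{|\hat f|^2}{k^4}\,dk\le CR^2[f]_{2R}^2 .\end{aligned}$$
This proves (i).

2. Rescale $B$ to the unit ball, and let $b_0=rb(y)$. Let $u$ be the multiple of $\phi e^{-b_0\cdot x}$ with mean one on $2B$. By Poincaré's inequality, $\|u-1\|_{H^1(2B)}\le C\varepsilon_B$. The Hartree equation becomes
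$$\Delta u+2b_0\cdot\nabla u=(c'+V')u,\qquad\|V'\|_{L^2(2B)}\le\delta_B',$$
with a constant $c'$. Testing against a fixed cutoff function gives $|c'|\le C\varepsilon_B$.

Thus $\Delta(u-1)=qu+q'$, with $q$ and $q'$ of size $O(\varepsilon_B)$ in $L^2$. Now apply interior estimates on shrinking balls, starting from $u\in L^6$. They show that $u-1$ is $O(\varepsilon_B)$ in $W^{2,3/2}\subset L^{14}$, then in $W^{2,7/4}\subset L^\infty$, and finally in $H^2(B)$. This proves (ii).

3. We estimate the bad mass $m=\int_{\rm bad}\bar n_B\,d\pi$, using (2.4).

- Balls that violate the first condition contribute at most $CR^2\log^2L\,\|\nabla\phi\|_2^2\le CNL^{-1}\log^6L$.
- By (i), balls that violate the second condition satisfy $\int|B|\,d\pi\le CNL^{-1}\log^{14}L$. By Hölder's inequality, they contribute at most $CNL^{-2/3}\log^{10}L$.
- Balls that violate the third condition satisfy $\bar n_B\le L^{-2/3}\int_B\rho^3$.

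Hence $m\le CNL^{-2/3}\log^{10}L$.

Since $\|\rho\|_{L^2(B)}^2\le\bar n_B^{1/2}(\int_B\rho^3)^{1/2}$, the first term in (iii) is at most
$$Cm^{5/6}N^{1/6}\le CNL^{-5/9}\log^9L\le CN/R.$$
For the second term, Sobolev's inequality gives $r^{1/2}\|\rho\|_{L^2(B)}\le C(r\|\nabla\phi\|_{L^2(B)}^2+\bar n_B/r)$. This integrates to at most $CN/R$. ∎

On a good ball, (ii) with $b=0$ shows that $\rho=(1+O(1/\log L))\,\bar n_B/|B|$ uniformly. For a charge with background $1_B\rho$ and $n$ points, Lemma 1.1(iii) then reads
$$\widetilde W\ge r^{-1}\big(c(n-\bar n_B)^2-C\bar n_B^{4/3}-C\bar n_B-Cn\big).\tag{2.6}$$

### 2.3 Energy of the nuclei

We first construct nuclei for the upper bound.

**Lemma 2.3** (Trial nuclei). *Let $\rho_*(x)=(1-L^{-2/3})\Phi(x/L)^2$. There is a random configuration $\nu$ with*
$$\mathbb E\nu=\rho_*,\qquad\operatorname{Var}\nu(\mathbb R^3)\le CNR,\qquad\mathbb EW(\nu-\rho_*)\le e_{\rm J}\int\rho_*^{4/3}+CN\frac{\log L}R.$$

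*Proof.* 1. Cover $\{|x|\le L\log^2L\}$ by grid cubes of side $R$. Let $Q_0$ be one of them, with center $y$. Take the inversion associated with $y$ and $b=\frac12\nabla\log\rho_*(y)$.

Put $\rho_1=\min_{Q_0}\rho_*/\Omega^3$ and $\omega=\rho_1^{1/3}\Omega$. By (1.4),
$$\omega^3\le\rho_*\le(1+C\beta^2)\,\omega^3\quad\text{on }Q_0.$$
The map $\mathcal M(x)=\rho_1^{1/3}(\mathcal Ix-p)$ has Jacobian $\omega^3$; if $b=0$ we set $p=0$. It sends $Q_0$ to a 2-bi-Lipschitz image of a cube of side $s_0=\rho_1^{1/3}R$.

2. On each dyadic cube $Q\subset\mathcal M(Q_0)$ from (1.5), take an independent charge $g$ from Lemma 1.2(i), and pull it back by $\mathcal M$. The result is balanced and has background $\omega^3$. By (1.3), its energy is $W_F(g)$ with $F=\omega^{1/2}\circ\mathcal M^{-1}$.

If $b=0$, then $F$ is constant. Otherwise $F(\xi)$ is proportional to $|\xi|$, and $|\xi|\ge c\rho_1^{1/3}L$ on $\mathcal M(Q_0)$. Therefore, in the norm of the ball circumscribed about $Q$,
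$$F=F_Q\big(1+\ell+O(\beta^2)\big),$$
where $F_Q$ is constant and $\ell=O(\beta)$ is affine and odd about the center of $Q$.

By reflection invariance, $\mathbb EW_{1,\ell}(g)=0$. Lemma 1.1(ii) and (1.6) give
$$\mathbb EW_F(g)\le F_Q^2\big(e_{\rm J}s^3+Cs^2+C\beta^2s^3\big),\qquad F_Q^2s^3=(1+O(\beta^2))\int_{\mathcal M^{-1}Q}\omega^4 .$$
By (1.5), the sum over all $Q$ is at most
$$(e_{\rm J}+C\beta^2)\int_{Q_0}\rho_*^{4/3}+C\rho_1R^2\log L .$$

3. Do this independently for every $Q_0$. Represent all of the remaining background by an independent Poisson process. The mean energies add, and the uncovered exterior region is negligible because $\Phi$ decays exponentially. Since $\sum_{Q_0}\rho_1R^3\le CN$, this proves the energy bound. By (1.6), the variance is at most $C\sum s^4+N\le CNR$. ∎

The matching lower bound is the main step in the classical part of the proof. We return to the Hartree minimizer $\phi$.

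**Lemma 2.4** (Local density approximation). *For every $b$ satisfying (2.5),*
$$W(f)\ge e_{\rm J}\int\rho^{4/3}-CR\sqrt N\,\|\nabla\phi-b\phi\|_2-CN\frac{\log L}R .$$

*Proof.* 1. For $B=B(y,r)$ define
$$\widetilde W_B=W(1_Bf)-\frac16\iint_{B\times B,\ x\ne x'}\frac{b(x)\cdot(x+x'-2y)}{|x-x'|}\,df(x)\,df(x').$$
For fixed $x,x',r$, the set of centers $y$ with $x,x'\in B(y,r)$ is symmetric about $(x+x')/2$. The added term thus integrates to zero over $y$, and (1.2) becomes
$$W(f)=\int\widetilde W_B\,d\pi+\frac12[f]_{2R}^2-\frac{3N}{4R}.\tag{2.7}$$

Write $n=\nu(B)$ and $\bar n=\bar n_B$. By Lemma 1.1(ii), the added term is at most $C\beta(S_a(1_Bf)+n/a)$ in absolute value, for every $a\le r$. So Lemma 1.1(iii) applies to $\widetilde W_B$. With Lemma 2.2(iii) we obtain
$$\int_{\rm bad}\widetilde W_B\,d\pi\ge-CN/R.\tag{2.8}$$

2. We claim that on good balls
$$\widetilde W_B\ge(e_{\rm J}-C\varepsilon_B)\int_B\rho^{4/3}-C\,\frac{n+\bar n}r\,\log L.\tag{2.9}$$
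This is clear if $\widetilde W_B\ge0$, and it follows from (2.6) if $\bar n\le1$. In the remaining case, (2.6) gives $|n-\bar n|\le C\bar n^{2/3}$. Lemma 1.1(i) with $a=r\bar n^{-1/3}$ then gives
$$S_a(1_Bf)+n/a\le C\bar n^{4/3}/r\le C\int_B\rho^{4/3}.\tag{2.10}$$

Take the inversion associated with $y$ and $b(y)$, and put
$$\rho_1=\inf_B\rho/\Omega^3,\qquad\theta=\rho_1\Omega^3/\rho\le1,\qquad F=\theta\,\Omega^{-1/2}.$$
By Lemma 2.2(ii) and (1.4), $\|F-1+\frac13b(y)\cdot(x-y)\|_B\le C\varepsilon_B$. Also $r\|b-b(y)\|_B\le C\beta^2$. Expanding $W_F$ and using Lemma 1.1(ii) with (2.10), we find
$$|\widetilde W_B-W_F(1_Bf)|\le C\varepsilon_B\int_B\rho^{4/3}.\tag{2.11}$$

Now keep each nucleus $X_k\in B$ independently with probability $\theta(X_k)$, and call the resulting configuration $\nu'$. Since the diagonal is excluded from $W$, formula (1.3) gives
$$W_F(1_Bf)=\mathbb E\,W_{\Omega^{-1/2}}\big(\nu'-\rho_1\Omega^31_B\big)=\mathbb E\,W\big(\mathcal I_\#\nu'-\rho_11_{\mathcal I(B)}\big).$$
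The set $\mathcal I(B)$ is a ball, and $\nu'$ has at most $n$ points. Lemma 1.2(ii) therefore yields
$$W_F(1_Bf)\ge\rho_1^{1/3}\big(e_{\rm J}n-Cn^{2/3}\log L\big)\ge e_{\rm J}\rho_1^{1/3}\bar n-C\,\frac{\bar n}r\log L .$$
Finally, $\bar n\ge\rho_1\int_B\Omega^3\ge(1-C\beta^2)\rho_1|B|$. By Jensen's inequality, $\rho_1^{1/3}\bar n\le(1+C\beta^2)\int_B\rho^{4/3}$. Together with (2.11), this proves (2.9).

3. It remains to integrate the error $\varepsilon_B\int_B\rho^{4/3}$. We use Cauchy–Schwarz, (2.4) and Lemma 2.2(i). First,
$$\int\delta_B(b)\int_B\rho^{4/3}\,d\pi\le R\int\|\nabla\phi-b\phi\|_{L^2(2B)}\Big(\int_B\rho^{5/3}\Big)^{1/2}d\pi\le CR\sqrt N\,\|\nabla\phi-b\phi\|_2 .$$
Second,
$$C\int\delta_B'\int_B\rho^{4/3}\,d\pi\le C\frac{R^3}{L^2}[f]_{2R}\Big(\int\rho^{8/3}\Big)^{1/2}\le\frac12[f]_{2R}^2+C\frac{R^6}{L^4}N .$$
The term $\frac12[f]_{2R}^2$ is absorbed in (2.7), and both $\beta^2$ and $R^6L^{-4}$ are $o(1/R)$. Since $e_{\rm J}<0$, the lemma follows from (2.7)–(2.9). ∎

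### 2.4 Correlation energy

The last two terms of (2.3) are bounded below by the local Bogoliubov energy.

**Lemma 2.5** (Correlation energy). *Uniformly in $\nu$,*
$$\sum_ih_i+W(\mu-\rho)\ge-I_0L^{-1/2}\int\rho^{5/4}-o(NL^{-1/2}).$$

*Proof.* 1. Write the wave function as $\Psi=F\prod_j\phi(x_j)$. Since $h\phi=0$,
$$\Big(\Psi,\sum_ih_i\Psi\Big)=L^2\int d\pi(B)\sum_i\int1_B(x_i)\,|\nabla_iF|^2\prod_j\rho(x_j)\,dx .$$
Apply (1.2) to $\mu-\rho$ and drop the term $[\mu-\rho]_{2R}^2$. The bad balls contribute at least $-CN/R$, by Lemmas 1.1(iii) and 2.2(iii).

For a good ball $B$, fix which particles lie in $B$, as well as the positions of the others. Let $n$ be the number inside. After rescaling $B$ to the unit ball, we are left with $L^2r^{-2}$ times the operator of Lemma 1.4. Here $\kappa=r/L^2$, and $m$ is proportional to the rescaled $\rho$.

2. Fix $\epsilon\in(0,1)$. If $n>(1+\epsilon)\bar n_B$, then (2.6) bounds the energy in $B$ below by $-C_\epsilon n/r$.

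Otherwise $n\le CL^{11/6}\log^6L$, while $\kappa\le L^{-3/2}\log^2L$. Take $M=L$. Up to powers of $\log L$,
$$\kappa n^{4/3}/M\lesssim L^{-1/18},\qquad\kappa^2nM\lesssim L^{-1/6}.$$
So Lemma 1.4 applies for large $L$. It bounds the energy in $B$ below by
$$-(1+\epsilon)I_0L^{-1/2}|B|^{-1/4}n^{5/4}-C_\epsilon\frac nr\ \ge\ -(1+C\epsilon)I_0L^{-1/2}\int_B\rho^{5/4}-C_\epsilon\frac nr,$$
where we used Jensen's inequality.

Integrate over $B$ and use $N/R=o(NL^{-1/2})$. Letting $\epsilon\to0$ after $L\to\infty$ completes the proof. ∎

### 2.5 Ground state energy

*Proof of Theorem 2.1.*

**Upper bound.** 1. Let $\rho_*$ and $\nu$ be as in Lemma 2.3, and put $\phi_*=\sqrt{\rho_*}$. Fix $\Lambda>1$, and consider the grid cubes $Q$ of side $R$ contained in $\{|x|\le\Lambda L\}$. In each of them take the real normalized Dirichlet modes $u_{Q,k}$ with
$$k\in(\pi/R)\mathbb N^3,\qquad\Lambda^{-1}\le L^{1/2}|k|\le\Lambda.$$
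Let $\rho_Q=\min_Q\rho_*$. Let $\lambda_{Q,k}\le C_\Lambda$ be the minimizer in (1.8) for $t=L^2k^2$ and $w=4\pi\rho_Q/k^2$. Define
$$\gamma=\sum\lambda_{Q,k}\,u_{Q,k}\otimes u_{Q,k},\qquad\alpha=-\sum\sqrt{\lambda_{Q,k}(1+\lambda_{Q,k})}\;u_{Q,k}\otimes u_{Q,k}.$$
We use the Bogoliubov variational state associated with $(\gamma,\alpha,\phi_*)$ [Na11, Section 1.4]. It is the coherent shift by $\phi_*$ of the quasi-free pure state with density matrices $\gamma$ and $\alpha$.

2. Extend $H_\nu$ to Fock space. Since $\mathbb E\nu=\rho_*$, we have $\mathbb EW(\mu-\nu)=W(\mu-\rho_*)+\mathbb EW(\nu-\rho_*)$. Wick's theorem gives
$$\begin{aligned}\mathbb E\langle H_\nu\rangle={}&L^2\|\nabla\phi_*\|_2^2+\mathbb EW(\nu-\rho_*)\\&+\sum_{Q,k}\Big[\lambda_{Q,k}L^2k^2+2W(u_{Q,k}\phi_*)\Big(\lambda_{Q,k}-\sqrt{\lambda_{Q,k}(1+\lambda_{Q,k})}\Big)\Big]\\&+\frac12\iint\frac{\gamma(x,x)\gamma(x',x')+\gamma(x,x')^2+\alpha(x,x')^2}{|x-x'|}\,dx\,dx' .\end{aligned}$$
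By Lemma 2.3, the first line is at most $-A_1N+o(NL^{-1/2})$.

The kernels $\gamma$ and $\alpha$ are bounded by $C_\Lambda L^{-3/2}$ and supported where $|x|,|x'|\le\Lambda L$. The third line is therefore at most $C_\Lambda L^2=o(NL^{-1/2})$.

For the second line, duality gives
$$2W(u_{Q,k}\phi_*)\ge4\pi\,\frac{\big(\int u_{Q,k}^2\phi_*\big)^2}{\|\nabla u_{Q,k}\|_2^2}\ge\frac{4\pi\rho_Q}{k^2}.$$
So that line is at most $-\sum_{Q,k}\Theta(L^2k^2,4\pi\rho_Q/k^2)$. Since $L^{1/2}\ll R\ll L$, this is a Riemann sum. By (1.9) it equals $-NL^{-1/2}(A_2-\epsilon_\Lambda+o(1))$, where $\epsilon_\Lambda\to0$ as $\Lambda\to\infty$.

3. It remains to fix the particle numbers. Let $e(n,k)$ be the lowest energy of $n$ bosons and $k$ nuclei in our units, with $L$ kept fixed. It is nonincreasing in $n$ and $k$, because surplus particles can be sent to infinity. In particular $e(N,N)\le0$. By [DL67], $e(n,k)\ge-CL^{-2}(n+k)^{5/3}$.

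Let $Z$ be either the number of bosons or the number of nuclei in the trial state. Since $\operatorname{Tr}\gamma\le C_\Lambda L^{3/2}$, we have $\mathbb EZ\le N-\frac12L^{7/3}$. By Wick's theorem or Lemma 2.3, respectively, $\operatorname{Var}Z\le C_\Lambda NR$.

On $\{Z>N\}$ we have $1\le Z/N\le(Z-\mathbb EZ)/(N-\mathbb EZ)$. Hence
$$L^{-2}\,\mathbb E\big[Z^{5/3}1_{Z>N}\big]\le C_\Lambda N\cdot NR\,L^{-14/3}=o(NL^{-1/2}).$$
It follows that $e(N,N)\le\mathbb E\langle H_\nu\rangle+o(NL^{-1/2})$. Letting $\Lambda\to\infty$ gives the upper bound in (2.2).

**Lower bound.** 1. By the upper bound, it suffices to consider $\nu$ with $\inf\operatorname{spec}H_\nu\le-A_1N$. By (2.3) and Lemma 2.5,
$$\inf\operatorname{spec}H_\nu\ge\mathcal H_\nu-I_0L^{-1/2}\int\rho^{5/4}-o(NL^{-1/2}).\tag{2.12}$$
In particular, $\mathcal H_\nu\le-A_1N+CNL^{-1/2}$.

Put $u(x)=\phi(Lx)$, so that $\|u\|_2=1$. Lemma 2.4 with $b=0$ and (2.4) give $\mathcal H_\nu\ge N\mathcal E(u)-C\beta N$. By (2.1), after a translation,
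$$\|u-\Phi\|_{H^1}^2\le C\beta.\tag{2.13}$$

2. Now take $b(x)=L^{-1}(\nabla\log\Phi)(x/L)$, which satisfies (2.5). Then
$$(\nabla\phi-b\phi)(Lx)=L^{-1}\big[\nabla(u-\Phi)-(u-\Phi)\nabla\log\Phi\big](x),$$
so $\|\nabla\phi-b\phi\|_2^2\le CL\beta$. A second application of Lemma 2.4 gives
$$\mathcal H_\nu\ge N\mathcal E(u)-C\beta^{3/2}N-CN\frac{\log L}R\ge-A_1N-o(NL^{-1/2}).$$
By (2.13), $\int\rho^{5/4}=N(\int\Phi^{5/2}+o(1))$. Inserting both facts in (2.12) proves (2.2). Multiplying by $L^2=N^{2/3}$ gives the expansion of $E(N)$.

3. Finally, let $\chi\in C_c^\infty(\mathbb R^3)$. By Cauchy–Schwarz in Fourier space and (2.4),
$$\Big|\int\chi(x/L)\,d(\nu-\rho)\Big|\le C_\chi L^{1/2}[f]_{2R}\le C_\chi L^2=o(N).$$
Together with (2.13), this gives the convergence of the distribution of the nuclei. ∎

## Appendix

*Proof of Lemma 1.1.* By scaling we may take $r=1$ in (ii).

1. Let $\Sigma=\sum_{k\ne l}Y_a(X_k-X_l)$. Let $n_Q$ be the numbers of points in the cubes of a grid of side $a/4$. Points in the same cube satisfy $Y_a\ge c/a$, so $\sum n_Q^2\le Ca\Sigma+n$. Since $Y_a*Y_a\le Ca\,1_{|x|\le2a}$,
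$$\|Y_a*\nu\|_2^2\le Ca\sum_Qn_Q^2\le Ca^2(\Sigma+n/a).$$
By Cauchy–Schwarz,
$$2\int(Y_a*\nu)\,\rho\le\tfrac14\Sigma+C\big(n/a+a^2\|\rho\|_2^2\big).$$
Also $0\le\int(Y_a*\rho)\rho\le Ca^2\|\rho\|_2^2$.

Thus, up to errors $C(n/a+a^2\|\rho\|_2^2)$, we have $2W(f)\ge[f]_a^2+\frac34\Sigma$ by (1.1), and $S_a(f)\le[f]_a^2+\frac54\Sigma$. This proves the first claim in (i). Optimizing over $a$ gives the second.

2. By the formula for $\widehat w_a$, the quantity $[f]_a$ is equivalent to the norm of $f$ dual to
$$\|u\|_{*}=\big(\|\nabla u\|_2^2+a^2\|\Delta u\|_2^2\big)^{1/2}.$$
Testing with a cutoff function equal to one on $B$ gives $(n-\bar n)^2\le C[f]_a^2$, because $a\le1$.

Next, extend $F$ to a compactly supported function with $\|F\|_{H^2}\le C\|F\|_B$. The Sobolev and Agmon inequalities give
$$\|u\|_6\le C\|u\|_*,\qquad\|u\|_\infty+\|\nabla u\|_3\le Ca^{-1/2}\|u\|_* .$$
Since $F\in L^\infty$, $\nabla F\in L^3\cap L^6$ and $\Delta F\in L^2$, the product rule yields $\|Fu\|_*\le C\|F\|_B\|u\|_*$. By duality, $[Ff]_a\le C\|F\|_B[f]_a$.

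Now split the kernel of $W_{F,G}$ as $Y_a+w_a$. The first part is at most $\|F\|_\infty\|G\|_\infty S_a(f)$ in absolute value. The second is at most $[Ff]_a[Gf]_a+C\|F\|_\infty\|G\|_\infty\,n/a$. This proves (ii).

3. By (i) and (ii), for all $a\le r$,
$$\widetilde W\ge\frac cr(n-\bar n)^2-C\big(n/a+a^2\|\rho\|_2^2\big).$$
Choose $a=\min\big(r,n^{1/3}\|\rho\|_2^{-2/3}\big)$, or let $a\to0$ if $n=0$. The error is then at most $C(n^{2/3}\|\rho\|_2^{2/3}+n/r)$. Finally, $n^{2/3}\le\bar n^{2/3}+|n-\bar n|^{2/3}$, and Young's inequality gives
$$C|n-\bar n|^{2/3}\|\rho\|_2^{2/3}\le\frac c{2r}(n-\bar n)^2+C'r^{1/2}\|\rho\|_2 .$$
This proves (iii). ∎

## References

[AS21] S. Armstrong and S. Serfaty, Local laws and rigidity for Coulomb gases at any temperature, Ann. Probab. 49 (2021).

[BF76] D. Brydges and P. Federbush, A note on energy bounds for boson matter, J. Math. Phys. 17 (1976).

[CLY88] J. G. Conlon, E. H. Lieb and H.-T. Yau, The $N^{7/5}$ law for charged bosons, Commun. Math. Phys. 116 (1988).

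[Dy67] F. J. Dyson, Ground-state energy of a finite system of charged particles, J. Math. Phys. 8 (1967).

[DL67] F. J. Dyson and A. Lenard, Stability of matter. I, J. Math. Phys. 8 (1967).

[Fo61] L. L. Foldy, Charged boson gas, Phys. Rev. 124 (1961).

[GS95] G. M. Graf and D. Schenker, On the molecular limit of Coulomb gases, Commun. Math. Phys. 174 (1995).

[HS02] C. Hainzl and R. Seiringer, General decomposition of radial functions on $\mathbb R^n$ and applications to $N$-body quantum systems, Lett. Math. Phys. 61 (2002).

[Kw89] M. K. Kwong, Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\mathbb R^n$, Arch. Rational Mech. Anal. 105 (1989).

[LLS18] M. Lewin, E. H. Lieb and R. Seiringer, Statistical mechanics of the uniform electron gas, J. Éc. polytech. Math. 5 (2018).

[LLS19] M. Lewin, E. H. Lieb and R. Seiringer, Floating Wigner crystal with no boundary charge fluctuations, Phys. Rev. B 100 (2019).

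[LNSS15] M. Lewin, P. T. Nam, S. Serfaty and J. P. Solovej, Bogoliubov spectrum of interacting Bose gases, Comm. Pure Appl. Math. 68 (2015).

[Li79] E. H. Lieb, The $N^{5/3}$ law for bosons, Phys. Lett. A 70 (1979).

[Li81] E. H. Lieb, Thomas–Fermi and related theories of atoms and molecules, Rev. Mod. Phys. 53 (1981).

[LN75] E. H. Lieb and H. Narnhofer, The thermodynamic limit for jellium, J. Stat. Phys. 12 (1975).

[LS10] E. H. Lieb and R. Seiringer, *The Stability of Matter in Quantum Mechanics*, Cambridge University Press, 2010.

[LS01] E. H. Lieb and J. P. Solovej, Ground state energy of the one-component charged Bose gas, Commun. Math. Phys. 217 (2001).

[LS04] E. H. Lieb and J. P. Solovej, Ground state energy of the two-component charged Bose gas, Commun. Math. Phys. 252 (2004).

[Lio84] P.-L. Lions, The concentration-compactness principle in the calculus of variations. The locally compact case, part 2, Ann. Inst. H. Poincaré Anal. Non Linéaire 1 (1984).

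[Na11] P. T. Nam, Bogoliubov theory and bosonic atoms, arXiv:1109.2875.

[Se23] S. Serfaty, Gaussian fluctuations and free energy expansion for Coulomb gases at any temperature, Ann. Inst. H. Poincaré Probab. Stat. 59 (2023).

[So06] J. P. Solovej, Upper bounds to the ground state energies of the one- and two-component charged Bose gases, Commun. Math. Phys. 266 (2006).

[We86] M. I. Weinstein, Lyapunov stability of ground states of nonlinear dispersive evolution equations, Comm. Pure Appl. Math. 39 (1986).
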